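\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\WR}{\mathcal{WR}}
\newcommand{\Sp}{\mathrm{Sp}_4(\mathbb Z)}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cpf}[1]{\noindent\textit{Proof of Claim \ref{#1}.}}
\newcommand{\cend}{\hfill$\blacksquare$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Property (T) C$^*$-superrigid groups that are not W$^*$-superrigid}
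\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that there is a continuum of torsion-free icc groups with property (T) which are determined by their reduced $C^*$-algebras but not by their von Neumann algebras. The proof compares two group structures on one $C^*$-algebra along paths of representations that contain the compact operators.

The same method shows that $\Z^d\wr\Gamma$ is $C^*$-superrigid whenever $\Gamma$ is a torsion-free exact group with trivial amenable radical, or is free abelian of finite rank. In particular, $\Z\wr\Z$ is an icc amenable $C^*$-superrigid group.
\end{abstract}

\section{Introduction}

A countable group $G$ acts on $\ell^2G$ by left translations. The norm closure of $\mathbb C[G]$ in this representation is the \emph{reduced $C^*$-algebra} $C_r^*(G)$, and the weak closure is the \emph{von Neumann algebra} $\mathrm L(G)$. One calls $G$ \emph{$C^*$-superrigid} if $C^*_r(G)\cong C^*_r(H)$ forces $G\cong H$ for every group $H$, and \emph{$W^*$-superrigid} if $\mathrm L(G)\cong\mathrm L(H)$ does. This paper concerns the gap between the two notions.

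For amenable groups the gap is familiar. All icc amenable groups have the same von Neumann algebra \cite{Co76}, whereas $C^*$-superrigidity is known for torsion-free abelian groups \cite{Sc74} and for several related classes, such as free nilpotent groups \cite{Om20}; see also \cite{ER18}. These groups are not icc, and it is recorded as open in \cite{AMCFQ26} whether an icc amenable group can be $C^*$-superrigid.

For nonamenable groups, $W^*$-superrigidity was discovered in \cite{IPV13}, and examples with property (T) were found in \cite{CIOS23}. Nonamenable $C^*$-superrigid groups have usually been obtained by proving $W^*$-superrigidity and invoking uniqueness of the trace \cite{CI18,CD26}. Ariza Mej\'ia, Chifan and Fern\'andez Quero \cite{AMCFQ26} gave the first, and to our knowledge the only, nonamenable groups that are $C^*$-superrigid but not $W^*$-superrigid. Their continuum of examples consists of infinite direct sums. None is finitely generated, and $W^*$-superrigidity fails because their factors are McDuff.

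Both kinds of rigidity have recently been shown to fail in prominent cases. Curda, Hua and Slutsky proved that nonabelian free groups are not $C^*$-superrigid \cite{CHS26}. Connes' rigidity conjecture for icc property (T) groups was disproved in \cite{OAI26,Zh26} and in \cite{An26}. We show that the two notions differ even among property (T) groups.

\begin{thm}\label{main}
There are $2^{\aleph_0}$ pairwise non-isomorphic torsion-free icc groups with property (T) which are $C^*$-superrigid but not $W^*$-superrigid.
\end{thm}

\noindent In particular, these groups are finitely generated and their factors are full. The failure of $W^*$-superrigidity comes from the theta-characteristic twist of \cite{An26}. Our contribution is the $C^*$-superrigidity.

\subsection{Main results}

We work with the following groups. The notation $\WR$ for wreath-like products is recalled in Definition \ref{wlp}.

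\begin{defn}\label{classB}
The class $\mathcal B$ consists of the groups $G$ of the following three types, where $d,n\geq1$ are integers.
\begin{enumerate}
\item[(I)] $G\in\WR(\Z^d,\Gamma)$, where $\Gamma$ is a nontrivial torsion-free exact group with trivial amenable radical.
\item[(II)] $G=\Z^d\wr\Gamma$, where $\Gamma=\Z^n$.
\item[(III)] $G=\Z^4\rtimes W$, where $W\in\WR(\Z^2,\Gamma)$, the group $\Gamma$ is a finitely generated torsion-free subgroup of a hyperbolic group, and $W$ acts through a surjection $\Gamma\to\Sp$.
\end{enumerate}
\end{defn}

\begin{thm}\label{rigid}
Every group in $\mathcal B$ is $C^*$-superrigid.
\end{thm}

\noindent The groups in Theorem \ref{main} are of type (III). Types (I) and (II) provide elementary examples.

\begin{cor}\label{wreath}
Let $\Gamma$ be a nontrivial countable torsion-free group which is either exact with trivial amenable radical, or free abelian of finite rank. Then $\Z^d\wr\Gamma$ is $C^*$-superrigid but not $W^*$-superrigid, for every $d\geq 1$. In particular:
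\begin{enumerate}
\item[(a)] $\Z\wr\Z$ is an icc amenable $C^*$-superrigid group.
\item[(b)] Every countable torsion-free exact group embeds in a torsion-free group that is $C^*$-superrigid but not $W^*$-superrigid.
\end{enumerate}
\end{cor}

\noindent Part (a) answers the question from \cite{AMCFQ26}. The corollary applies to $\Z\wr\mathbb F_2$, although $\mathbb F_2$ itself is not $C^*$-superrigid.

The proof has three stages. Write $C_r^*(G)$ as a twisted crossed product $C(X)\rtimes\Gamma$, with $X$ an infinite-dimensional torus. Points with discrete orbit give representations that contain the compact operators. This is a classical observation \cite{Gr77}, used for lamplighter groups in \cite{Be26}. We first deform tensor products of such representations to find a large abelian normal subgroup in any $H$ with $C_r^*(H)=C^*_r(G)$. We then show that discrete orbits are abundant enough to carry the homotopy type of $X$. This identifies $H$ with $G$, up to the Chern class of a line bundle. Finally, we use the class of the unit in $K_0$ to show that this Chern class vanishes. The last stage is where the two algebras differ, since the twist of \cite{An26} comes from a line bundle that is trivial measurably but not topologically.

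We do not know whether Corollary \ref{wreath} holds for every nontrivial torsion-free $\Gamma$, nor whether the groups in Theorem \ref{main} can be replaced by finitely presented ones. Unlike \cite{AMCFQ26}, we do not describe the $*$-isomorphisms themselves.

\paragraph{Outline of the paper.} Section \ref{Sec:WR} constructs the property (T) groups and shows that they are not $W^*$-superrigid. Section \ref{Sec:prel} develops the $C^*$-algebraic tools. Section \ref{Sec:normal} finds the abelian normal subgroup of $H$. Section \ref{Sec:rigid} reconstructs $H$ and proves the results above.

\section{Preliminaries on wreath-like product groups}\label{Sec:WR}

We only need the following case of the notion introduced in \cite{CIOS23}.

\begin{defn}\label{wlp}
For $1\leq d\leq\infty$, the class $\WR(\Z^d,\Gamma)$ consists of the extensions
\[1\longrightarrow(\Z\Gamma)^{\oplus d}\longrightarrow W\longrightarrow\Gamma\longrightarrow1\]
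in which conjugation induces the usual left $\Gamma$-module structure. The split extension is $\Z^d\wr\Gamma$.
\end{defn}

\noindent For $G\in\mathcal B$ we let $N$ be the kernel of $G\to\Gamma$. Thus $N=(\Z\Gamma)^{\oplus d}$ in types (I) and (II), and $N=\Z^4\oplus(\Z\Gamma)^{\oplus d}$ with $d=2$ in type (III). In type (III), $\Gamma$ is non-elementary and torsion-free, so it is again exact with trivial amenable radical. Every $G\in\mathcal B$ is torsion-free and exact. It is also icc, because nonzero elements of $N$ have infinite $\Gamma$-orbits and $(g-1)N$ is infinite for $g\neq e$.

\begin{thm}\label{existence}
There are $2^{\aleph_0}$ pairwise non-isomorphic groups of type (III) for which the kernel of $W\to\Sp$ has property (T). These groups have property (T).
\end{thm}

\begin{proof}
We adapt \cite[Proposition 2.11]{CIOS23}. Let $S$ be a torsion-free uniform lattice in $\mathrm{Sp}(2,1)$, and let $s\in S$ be an element that is not a proper power. By \cite{OW07}, there are a torsion-free hyperbolic group $\Omega$ and a surjection $\Omega\to\Sp\times S\times\Z$ whose kernel has property (T). A preimage $g$ of $(1,s,0)$ is not a proper power, so $\langle g\rangle$ is a maximal elementary subgroup.

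Let $K$ be the normal closure of $g^k$. For large $k$, the group $\Omega/K$ is hyperbolic \cite[Theorem 2.6]{CIOS23}, and its torsion elements are conjugate into the image of $\langle g\rangle$ \cite[Theorem 7.19]{DGO17}. As $S$ is residually finite, we can take $k$ to be the order of $s$ modulo a finite index normal subgroup $S_0$. The preimage $\Omega_0$ of $\Sp\times S_0\times\{0\}$ is normal, has infinite index, and meets $\langle g\rangle$ in $\langle g^k\rangle$. Hence $\Gamma=\Omega_0/K$ is torsion-free and surjects onto $\Sp$. By \cite[Corollary 2.9]{CIOS23}, $W_\infty=\Omega_0/[K,K]$ belongs to $\WR(\Z^\infty,\Gamma)$. The kernel of $W_\infty\to\Sp$ is a quotient of the preimage of $S_0$, so it has property (T). Since $\Z^4\rtimes\Sp$ has property (T), so does $\Z^4\rtimes W_\infty$. In particular, this group and $\Gamma$ are finitely generated.

Each surjection $\Z^\infty\to\Z^2$ gives a quotient $W\in\WR(\Z^2,\Gamma)$ of $W_\infty$. The resulting groups $\Z^4\rtimes W$ are quotients of $\Z^4\rtimes W_\infty$ by $2^{\aleph_0}$ distinct normal subgroups. A finitely generated group has only countably many homomorphisms to a given countable group, so we obtain $2^{\aleph_0}$ isomorphism classes.
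\end{proof}

\noindent The next result is the example of \cite{An26}, pulled back from $\Sp$ to $W$. We include a proof in the form we need.

\begin{prop}\label{notW}
The groups in Theorem \ref{existence} are not $W^*$-superrigid.
\end{prop}

\begin{proof}
Let $V=\Z^4$ carry its symplectic form. A \emph{refinement} is a map $q\colon V\to\Z/2$ with $q(k+l)=q(k)+q(l)+\langle k,l\rangle$. The group $\frac12V\rtimes\Sp$ acts on refinements, and on measurable functions on $\R^4$, by
\[((u,\gamma)q)(k)=q(\gamma^{-1}k)+\langle2u,k\rangle,\qquad ((u,\gamma)f)(x)=e^{2\pi i\langle u,x\rangle}f(\gamma^{-1}x).\]
Fix $q$ and let $\mathcal E$ be its stabilizer, an extension of $\Sp$ by $V$. By extending from a fundamental domain, we obtain a measurable $f\colon\R^4\to\T$ with
\[f(x+k)=(-1)^{q(k)}e^{\pi i\langle k,x\rangle}f(x),\qquad k\in V.\]
For $\alpha\in\mathcal E$ the function $\alpha f$ satisfies the same equation. Thus $b_\alpha=(\alpha f)/f$ is a $1$-cocycle of $\mathcal E$ with values in $L^\infty(\R^4/V)$, whose restriction to $V$ lists the characters of $\R^4/V$. Let $G'=\mathcal E\times_{\Sp}W$. The map $(\alpha,w)\mapsto b_\alpha u_w$ is a homomorphism from $G'$ to the unitary group of $L^\infty(\R^4/V)\rtimes W=\mathrm L(G)$. It sends nontrivial elements to unitaries of trace zero, and its image generates. Hence $\mathrm L(G')\cong\mathrm L(G)$.

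In both $G$ and $G'$, the subgroup $V$ is the largest finitely generated abelian normal subgroup. So if $G\cong G'$, then $V$ has a complement in $G'$, and $W\to\Sp$ lifts to $\mathcal E$. The lift sends the kernel of $W\to\Sp$ into $V$, so it kills this kernel by property (T). We get a splitting $\gamma\mapsto(u_\gamma,\gamma)$ of $\mathcal E$. Since $q(-k)=q(k)$, the vector $u=u_{-1}/2$ lies in $\frac12V$. Since $-1$ is central, $u_\gamma=u-\gamma u$. Hence $\Sp$ fixes the refinement $(-u,1)q$, which is then constant on the nonzero vectors of $V/2V$. This constant equals $\langle k,l\rangle$ for all distinct nonzero $k,l\in V/2V$, which is absurd.
\end{proof}

\section{Preliminaries on \texorpdfstring{C$^*$}{C*}-algebras}\label{Sec:prel}

\subsection{Induced representations and proper points}

In this section $G$ is a countable exact group and $N$ is an abelian normal subgroup of infinite index. Put $\Gamma=G/N$ and $A=C_r^*(G)$. Recall that exactness passes to quotients by amenable normal subgroups. We write $X=\widehat N$ additively, fix a translation invariant metric on it, and let $\exp\colon\Hom(N,\R)\to X$ be given by $\exp(\ell)=e^{2\pi i\ell}$. The algebra $A$ is a twisted reduced crossed product of $C(X)$ by $\Gamma$, with conditional expectation $E\colon A\to C(X)$. For $g\in\Gamma$, we write $u_g$ for the unitary of a chosen lift of $g$.

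For $x\in X$, the representation $\pi_x=\Ind_N^Gx$ acts on $\ell^2\Gamma$, with $\pi_x(f)\delta_g=f(gx)\delta_g$. It depends strongly continuously on $x$, and $\pi_{gx}\cong\pi_x$. We use Mackey's theorem that the commutant of a representation induced from an irreducible representation $\rho$ of a normal subgroup is a twisted group von Neumann algebra of the stabilizer of $\rho$ in the quotient. In particular, $\pi_x$ is irreducible exactly when $x$ has trivial stabilizer.

For a closed invariant set $Z\subset X$, let $I_Z$ be the ideal generated by $C_0(X\setminus Z)$. Let $A_Z=A/I_Z$, with norm $\|\cdot\|_Z$. A representation is \emph{supported on $Z$} if it annihilates $I_Z$. Exactness of $\Gamma$ gives $\|a\|_Z=\sup_{x\in Z}\|\pi_x(a)\|$; see \cite{KW99,Ex02}. Approximating elements of $I_Z$ by compactly supported ones, we get:
\begin{equation}\label{usc}
\text{if }\|a\|_Z<c,\text{ then }\|a\|_{Z'}<c\text{ for all closed invariant }Z'\text{ in some neighborhood of }Z.
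\end{equation}
Exactness also shows that if $R$ is an amenable normal subgroup of an exact group $H$, then the kernel of $C_r^*(H)\to C^*_r(H/R)$ is generated by the elements $v_r-1$, $r\in R$. Here $v_h$ denotes the canonical unitaries.

\begin{defn}
A continuous map $\gamma$ from a compact metric space $S$ to $X$ is \emph{proper} if there are $\eps>0$ and a finite set $F\subset\Gamma$ with $\dist(g\gamma(s),\gamma(s))\geq\eps$ for all $s\in S$ and $g\notin F$. A point is \emph{proper} if the corresponding constant map is, and \emph{free} if it is proper with trivial stabilizer. A representation is \emph{$X$-free} if it is equivalent to $\pi_x$ for a free point $x$.
\end{defn}

\noindent Proper points have finite stabilizers. Part (a) below is a form of excision \cite{AAP86}.

\begin{lem}\label{excision}
Let $x\in X$.
\begin{enumerate}
\item[(a)] Suppose that $x$ has trivial stabilizer. In any representation of $A$, an eigenvector of $C(X)$ with eigenvalue $x$ generates a copy of $\pi_x$. Every closed ideal not annihilated by $\pi_x$ contains $C_0(U)$ for some open $U\ni x$.
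\item[(b)] If $\pi_x(A)$ contains a nonzero compact operator, then $x$ is proper.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $0\leq f\leq1$ and the support of $f$ shrinks to $x$, then $\|faf-E(a)(x)f^2\|\to0$, as one checks on $C(X)u_g$. This gives the first assertion. For the second, choose $a$ in the ideal with $E(a)(x)=1$, and $f$ with $f(x)=1$ and $\|faf-f^2\|<1/2$. Then $(f^2-1/2)_+$ belongs to the ideal.

(b) If $\pi_x(a)$ is compact and nonzero, then $E(a^*a)(gx)=\|\pi_x(a)\delta_g\|^2$ is not identically zero and tends to $0$ as $g\to\infty$.
\end{proof}

\subsection{Families of finite type}

Let $(\Pi_s)_{s\in S}$ be a strongly continuous family of representations of $A$ on a fixed Hilbert space, indexed by a compact metric space. We say that it has \emph{finite type} if, locally on $S$, there is $a\in A$ such that the $\Pi_s(a)$ are finite rank projections with cyclic range which depend norm continuously on $s$. This notion does not refer to $G$. If $\gamma$ is proper, then $(\pi_{\gamma(s)})$ has finite type: near $s_0$, take for $a$ a function of small support that equals $1$ near $\gamma(s_0)$.

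Working near a point of $S$, we denote by $J$ the closed ideal of all $c\in A$ for which $s\mapsto\Pi_s(c)$ is norm continuous with compact values. It contains $a$. So each $\Pi_s$ is a finite direct sum of irreducible representations, none of which annihilates $a$.

\begin{lem}\label{family}
Let $(\Pi_s)$ have finite type.
\begin{enumerate}
\item[(a)] Suppose that $x$ is free and $\pi_x$ has multiplicity $m\geq1$ in $\Pi_{s_0}$. There is $f\in C(X)\cap J$, equal to $1$ near $x$ and with arbitrarily small support, such that $\Pi_s(f)$ is a projection of rank $m$ for all $s$ near $s_0$.
\item[(b)] Suppose that $s_i\to s_0$ and $\pi_{x_i}\subset\Pi_{s_i}$. There is a proper point $x$ such that $\pi_x$ contains an irreducible summand of $\Pi_{s_0}$. If $\pi_{x_i}\cong\Pi_{s_i}$, this summand can be prescribed.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By Lemma \ref{excision}, $J\supset C_0(U)$ for a neighborhood $U$ of $x$. So $x$ is isolated in the spectrum of $\Pi_{s_0}|_{C(X)}$, and its multiplicity is $m$. Take a bump function that isolates $x$ and apply functional calculus.

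(b) Let $a'=a$ in the first case. In the second, choose $a'\in J$ that is nonzero on the prescribed summand and zero on all inequivalent ones. In both cases $\|\pi_{x_i}(a')\|$ stays away from $0$. By \eqref{usc}, there is a subsequential limit $x=\lim g_ix_i$ with $\pi_x(a')\neq0$. Strong continuity gives $\|\pi_x(c)\|\leq\|\Pi_{s_0}(c)\|$ for $c\in J$. So $\pi_x|_J$ factors through the algebra of compact operators $\Pi_{s_0}(J)$, and $\pi_x$ contains a summand of $\Pi_{s_0}$ on which $a'\neq0$. Finally, $\pi_x(a)$ is nonzero and is a strong limit of projections of bounded rank. Lemma \ref{excision}(b) shows that $x$ is proper.
\end{proof}

\begin{prop}\label{paths}
Let $(\Pi_t)_{t\in[0,1]}$ have finite type, and let $O$ be the set of $t$ for which $\Pi_t$ has an $X$-free summand. Then $O$ is open. If $\Gamma$ is torsion-free and $O\neq\emptyset$, then $O=[0,1]$; if moreover one $\Pi_t$ is irreducible, then all are.
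\end{prop}

\begin{proof}
Let $\pi_x\subset\Pi_{t_0}$ with $x$ free, and take $f$ from Lemma \ref{family}(a) on an interval around $t_0$. For $g\neq e$, the operators $\Pi_t(f\cdot gf)$ form a norm continuous path of projections vanishing at $t_0$. So they vanish on the whole interval. Hence $\Pi_t(f)\Pi_t(A)\Pi_t(f)$ is commutative, and all eigenvalues of $C(X)$ on the range of $\Pi_t(f)$ are free points. Thus $O$ is open.

Now let $\Gamma$ be torsion-free, so that proper points are free. Then $O$ is closed by Lemma \ref{family}(b). Irreducibility is an open condition, as it means that $\Pi_t(aAa)$ is a full matrix algebra. To see that it is closed, let $t_i\to t_0$ with $\Pi_{t_i}$ irreducible, hence $X$-free. By Lemma \ref{family}(b), every irreducible summand of $\Pi_{t_0}$ is $X$-free. Each has multiplicity one, since otherwise $\Pi_{t_i}(f)$ would be an abelian projection of rank at least $2$ in an irreducible representation. Suppose there are two inequivalent summands, with associated functions $f,f'$. As above, $\Pi_t(f\cdot gf')=0$ for all $g\in\Gamma$ and all $t$ in an interval around $t_0$. Then $\Pi_{t_i}(f)$ and $\Pi_{t_i}(f')$ generate orthogonal nonzero ideals, a contradiction.
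\end{proof}

\subsection{Two group structures}\label{two}

Assume now that $\Gamma$ is torsion-free and that $A=C_r^*(H)$ for a second group $H$. Then $H$ is countable and exact. Given an amenable normal subgroup $R$ of infinite index, put
\[P=H/R,\qquad Y=\Hom(R,\T),\qquad\varpi_\chi=\Ind_R^H\chi\quad(\chi\in Y).\]
The preceding discussion applies to $H/[R,R]$, whose reduced $C^*$-algebra is a quotient of $A$. We call $x\in X$ and $\chi\in Y$ \emph{partners} if both are free and $\pi_x\cong\varpi_\chi$. The partners of a point, if any, form a single orbit.

\begin{lem}\label{partners}
The following hold.
\begin{enumerate}
\item[(a)] Let $(\chi_t)$ be a proper path in $Y$. If some $\varpi_{\chi_t}$ has an $X$-free summand and some $\chi_{t'}$ has trivial stabilizer, then every $\chi_t$ has a partner.
\item[(b)] Let $\gamma\colon S\to Y$ be a proper map whose values have partners. Every partner of $\gamma(s_0)$ extends, uniquely near $s_0$, to a continuous choice of partners of $\gamma(s)$. This choice is a proper map, and the corresponding eigenlines of $C(X)$ are norm continuous in $s$. The same holds with $X$ and $Y$ exchanged.
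\item[(c)] Let $Z\subset Y$ be closed and invariant. Let $C\subset Z$ be compact, open in $Z$, and disjoint from its nontrivial translates, and let $\phi\colon C\to X$ be a continuous choice of partners. In the quotient of $A$ determined by $Z$, let $I\cong C(C,\K(\ell^2P))$ be the ideal generated by $1_C$. There is a positive $f\in C(X)$ whose image lies in $I$ and is the field of projections onto the $\phi(\chi)$-eigenlines. If $R$ is abelian, the same holds with $X$ and $Y$ exchanged.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is Proposition \ref{paths}. For (b), take $f$ from Lemma \ref{family}(a) with $m=1$. The eigenvalue of $C(X)$ on the range of $\varpi_{\gamma(s)}(f)$ depends continuously on $s$, and it is the only point of its orbit where $f\neq0$. All assertions follow.

For (c), let $B$ consist of the $f\in C(X)$ with image in $I$. The eigenlines of the points $g\phi(\chi)$, $g\in\Gamma$, are orthogonal and norm continuous in $\chi$. So for $f\in B$ the function $(g,\chi)\mapsto f(g\phi(\chi))$ lies in $C_0(\Gamma\times C)$. The points $g\phi(\chi)$ are distinct, and $B$ contains all functions supported near any one of them, by Lemma \ref{excision}(a). By the Stone--Weierstrass theorem, $B\to C_0(\Gamma\times C)$ is onto. Lift the indicator function of $\{e\}\times C$.
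\end{proof}

\noindent By (b), choices of partners can be continued along proper paths and proper homotopies whose points have partners, exactly as for a covering map.

\subsection{General position}

Here $\Gamma$ need not be torsion-free. Suppose that there is a nonzero $\Gamma$-equivariant homomorphism $\psi\colon N\to\Z\Gamma$. For $\xi\in\R^\Gamma$ put $\widehat\xi=\exp\big(n\mapsto\sum_g\psi(n)_g\xi_g\big)\in X$. If $\|\xi\|_\infty$ is small, then all translates of $\widehat\xi$ are close to $0$. So perturbing a proper map by small enough $\widehat\xi$ keeps it proper.

\begin{lem}\label{GP}
For every $k$ there is a finite set $F\subset\Gamma$ with the following property. Given $\eta>0$ and a continuous $\gamma\colon S\to X$ with $S$ compact metric of dimension at most $k$, there are $\eps>0$ and a continuous $\xi\colon S\to[-\eta,\eta]^\Gamma$ such that $\gamma'=\gamma+\widehat\xi$ satisfies $\dist(g\gamma'(s),\gamma'(s))\geq\eps$ for all $s\in S$ and $g\notin F$.

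Consequently, every map from a finite-dimensional compact metric space to $X$ is homotopic to a proper map, and homotopic proper maps are properly homotopic.
\end{lem}

\begin{proof}
Choose $n_0,\dots,n_k\in N$ such that the $\psi(n_i)$ are nonzero with disjoint supports, and choose $p_i$ in the support of $\psi(n_i)$. Let $B$ be the union of the supports and $F=BB^{-1}$. For $g\notin F$ put $D_g(x)=(x(gn_i-n_i))_i\in\T^{k+1}$. It suffices to keep $D_g\circ\gamma'$ uniformly away from the identity.

Since $gB\cap B=\emptyset$, adding $t_i$ to $\xi$ at the site $gp_i$ multiplies the $i$-th coordinate of $D_g$ by $e^{2\pi i\psi(n_i)_{p_i}t_i}$ and fixes the other coordinates. Any map $S\to\T^{k+1}$ can be made to avoid the identity by an arbitrarily small change, because $\dim S\leq k$, and can then be pushed radially away from it. So by changing $\xi$ at the sites $gp_i$ by at most $\eta'$, where $\eta'$ is small, we can keep $D_g\circ\gamma'$ at distance at least $c\eta'$ from the identity. Here $c>0$ does not depend on $g$.

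Partition $\Gamma\setminus F$ into finitely many classes, in each of which the sets $gB$ are pairwise disjoint. The elements of one class can be treated simultaneously. Treat the classes in turn, with amplitudes $\eta\gg\eta_1\gg\eta_2\gg\cdots$ decreasing so fast that later steps destroy at most half of each earlier margin.

For the last assertion, perturb a homotopy between two proper maps. If $\eta$ is small, the straight-line homotopies joining its ends to the original maps are proper.
\end{proof}

\section{Abelian normal subgroups and \texorpdfstring{C$^*$}{C*}-equivalence}\label{Sec:normal}

From now on $G\in\mathcal B$ and $A=C_r^*(G)=C_r^*(H)$. \emph{All tensor products of representations are formed with respect to $H$.} We have $X=T\times(\T^d)^\Gamma$, where $T=\T^4$ in type (III) and $T$ is a point otherwise. Let $\Lambda\subset(\T^d)^\Gamma$ be the subgroup of finitely supported configurations. Let $\Lambda_1\subset\Lambda$ be the compact set of those supported on at most one site.

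\subsection{An amenable normal subgroup}

\begin{prop}\label{setup}
There are an amenable normal subgroup $R\lhd H$ of infinite index and a closed invariant set $Z\subset X$ with the following properties, where $\lambda_P$ is the regular representation of $P=H/R$.
\begin{enumerate}
\item[(a)] $I_Z=\ker\lambda_P$.
\item[(b)] $Z+\Lambda\not\subset Z+\Lambda_1$.
\item[(c)] If $y\in(Z+\Lambda)\setminus Z$, then $y$ is free and $\pi_y\otimes\lambda_P$ is supported on $Z\cup\Gamma y$.
\end{enumerate}
In types (I) and (III), $R$ is the amenable radical of $H$. In type (II), $R$ is abelian and $P$ is torsion-free.
\end{prop}

\begin{proof}
For any closed invariant $Z$, a point $y\in(Z+\Lambda)\setminus Z$ satisfies $\dist(gy,Z)\to0$ as $g\to\infty$, so it is free. Also, (a) implies that $P$ is infinite.

\smallskip\noindent\emph{Types (I) and (III).} Let $R$ be the amenable radical of $H$; that of $G$ is $N$. By \cite[Theorem 4.1]{BKKO17}, every trace on a reduced group $C^*$-algebra vanishes on the group elements outside the amenable radical. So the traces on $A$ are the states $\mu\circ E$, with $\mu$ an invariant probability measure on $X$. The GNS representation $\pi_\mu$ has kernel $I_{\operatorname{supp}\mu}$. It is induced from $R$, so $\pi_\mu\otimes\lambda_P$ is a multiple of $\pi_\mu$. Let $\mu_0$ correspond to the indicator function of $R$, and put $Z=\operatorname{supp}\mu_0$. This gives (a).

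As $C_r^*(P)$ has a unique trace, $\mu_0$ is the only invariant probability measure on $Z$. By Poincar\'e recurrence, it is also the only one on $Z+\Lambda_1$. If (b) failed, then $Z+\Lambda_1$ would contain $Z+(\T^d)^\Gamma$. It would then carry the product of the $T$-marginal of $\mu_0$ with every invariant probability measure on $(\T^d)^\Gamma$, a contradiction.

For (c), write $y=x_0+\xi$ with $x_0\in Z$ and $\xi\in\Lambda$. Let $U$ be a closed neighborhood of $x_0$ and let $F\ni e$ be finite and symmetric. Call $D\subset\Gamma$ \emph{$F$-separated} if $g^{-1}g'\notin F$ for distinct $g,g'\in D$. Let $Z(F,U)$ be the closed invariant set of all points $x+\sum_{g\in D}g\xi$, where $x\in Z$, $D$ is $F$-separated, and $g^{-1}x\in U$ for $g\in D$.

Choose $x$ according to $\mu_0$, and independently a subset $D'\subset\Gamma$ by fair coin tosses. Let $D$ consist of the $g$ with $D'\cap gF=\{g\}$ and $g^{-1}x\in U$. The law $\mu$ of $x+\sum_{g\in D}g\xi$ is invariant, and $y\in\operatorname{supp}\mu\subset Z(F,U)$. So $\pi_y\otimes\lambda_P$ is weakly contained in $\pi_\mu$ and is supported on $Z(F,U)$. The intersection of all the sets $Z(F,U)$ is $Z\cup\Gamma y$.

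\smallskip\noindent\emph{Type (II).} Now $H$ is amenable. The character space of $A$ is the compact group $\widehat H=\Hom(H,\T)$, which therefore has dimension $d+n$. After twisting by a character, we may assume that $G$ and $H$ have the same trivial representation. Fix $\Gamma_0<\Gamma$ of prime index $l\geq3$. For $x\in X^{\Gamma_0}$ and $\zeta\in\widehat\Gamma$, define $\pi_{x,\zeta}$ on $\ell^2(\Gamma/\Gamma_0)$ as follows: $N$ acts diagonally along the orbit of $x$, and $g\in\Gamma$ acts as $\zeta(g)$ times translation. On
\[\mathcal U=(X^{\Gamma_0}\setminus X^\Gamma)\times\widehat\Gamma,\]
a connected manifold of dimension $dl+n$, these representations are irreducible, and each equivalence class occurs finitely often.

By the theorems of Tits and Jordan, an amenable subgroup of $\mathrm U(l)$ has an abelian normal subgroup whose index is bounded in terms of $l$. So there is an integer $j$ such that $H^*=\langle h^j:h\in H\rangle$ has abelian image in every $\pi_{x,\zeta}$. Let $\mathcal U_0\subset\mathcal U$ be the closed set where this image is scalar. On $\mathcal U_0$ the projective image of $H$ has bounded exponent, so it is finite. Hence the character of $\pi\otimes\overline\pi$ defines a continuous map from $\mathcal U_0$ to a totally disconnected space. A finite group has finitely many irreducible projective representations, so each fibre of this map meets only finitely many orbits of $\widehat H$. Thus $\dim\mathcal U_0\leq d+n\leq\dim\mathcal U-2$, and $\mathcal U\setminus\mathcal U_0$ is dense and connected \cite[Theorems VI.7 and IV.4]{HW41}.

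On $\mathcal U\setminus\mathcal U_0$, since $l$ is prime, $H^*$ acts by $l$ distinct characters. Their eigenlines vary continuously, so the transitive action of $H$ on them is constant up to isomorphism. Passing to limits, every $\pi_{x,\zeta}$ permutes an orthogonal frame of lines by this action. As $\pi_{0,1}$ has abelian image, the point stabilizer $H_0$ is normal in $H$. So every $\pi_{x,\zeta}$ is abelian on $H_0$ and is unchanged by tensoring with $H_0^\perp\subset\widehat H$. Since $\pi_{0,1}$ is the sum of the characters in $\Gamma_0^\perp$, we get $\Gamma_0^\perp=H_0^\perp$ as sets of characters of $A$.

Apply this to a sequence $(\Gamma_i)$ such that each $g\neq e$ lies in only finitely many $\Gamma_i$. The subgroups $\Gamma_i^\perp=H_i^\perp$ converge to $\widehat\Gamma$ in the Hausdorff metric. So $\widehat\Gamma$ is a closed connected subgroup of $\widehat H$. Let $R$ be its annihilator and $Z=\{0\}$. Then $P$ is torsion-free, and (a) and (b) hold. The group $R$ lies in every $H_i$, and the representations considered separate the points of $A$, so $R$ is abelian.

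For (c), put $y_i=\sum_{g\in\Gamma_i}gy$. If $\zeta_i\in\Gamma_i^\perp$, then $\pi_{y_i}\otimes\zeta_i$ is supported on $\Gamma y_i$. These orbits converge to $\{0\}\cup\Gamma y$. Taking strong limits, $\pi_y\otimes\zeta$ is supported there for every $\zeta\in\widehat P$.
\end{proof}

\noindent Fix such $R$ and $Z$, and use the notation of Section \ref{two}. By a \emph{segment} we mean a path $y_t=y_0+\exp(t\xi)$, where $y_0\in Z+\Lambda$ and $\xi\colon\Gamma\to\R^d$ is finitely supported. We always write $\sigma_t=\pi_{y_t}$. Checking on $C_c(X\setminus Z)u_g$, we see that
\begin{equation}\label{normcont}
t\mapsto\sigma_t(a)\text{ is norm continuous with compact values, for every }a\in I_Z.
\end{equation}
This applies to $a=v_r-1$ for $r\in R$.

\begin{lem}\label{blocks}
Let $y\in(Z+\Lambda)\setminus Z$. Then $\pi_y|_R$ is the direct sum of the conjugates of a nontrivial irreducible representation $\rho$, each with the same finite multiplicity $m$. The stabilizer $P_\rho$ has order $m^2$, and $\Ind_R^H\rho\cong m\pi_y$. In particular, $\pi_y\otimes\lambda_P$ is a multiple of $\pi_y$.
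\end{lem}

\begin{proof}
The elements $v_r-1$ generate $I_Z$, and $\pi_y(I_Z)=\K$. So $\pi_y(C^*(R))\cap\K$ is nonzero. It is normalized by $H$, and $\pi_y$ is irreducible, so it acts nondegenerately and $H$ permutes its isotypic components transitively. This gives the first assertion.

The representation $\Ind_R^H\rho$ is contained in $\pi_y\otimes\lambda_P$, so it is supported on $Z\cup\Gamma y$. It has no $R$-invariant vectors, so no summand is supported on $Z$. It is therefore a multiple $m'\pi_y$. Its commutant is a twisted group von Neumann algebra of $P_\rho$, so $m'$ is finite and $|P_\rho|=m'^2$. Counting the multiplicity of $\rho$ gives $|P_\rho|=mm'$.
\end{proof}

\begin{lem}\label{stability}
Let $(y_t)$ be a segment, $x\in X$, $k\geq1$ and $\Pi_t=\pi_x\otimes\sigma_t^{\otimes k}$. Let $b\in C^*(R)$ and $f\in C(X)$ be positive elements that $\Pi_0$ sends to projections. Assume that $\Pi_0(f\cdot gf)=0$ for $g\neq e$, and that $\Pi_0(b)=\sum_{i=1}^m\Pi_0(c_ifc_i^*)$ with $c_i\in A$. Then, for small $|t|$, the spectral projection $q_t$ of $\Pi_t(b)$ for $(1/2,\infty)$ has rank at most $m$ in every irreducible representation of $\Pi_t(A)$. Moreover, $\|q_t-q_0\|\to0$ as $t\to0$.
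\end{lem}

\begin{proof}
The last assertion follows from \eqref{normcont}. Now $\Pi_t$ is the composition of $v_h\mapsto v_h^{\otimes(k+1)}$ with the representation $\pi_{(x,y_t,\dots,y_t)}$ of $C_r^*(G^{k+1})$. The orbit closure of $(x,y_t,\dots,y_t)$ varies continuously in the Hausdorff metric. By \eqref{usc} for $G^{k+1}$ and strong continuity, $t\mapsto\|\Pi_t(a)\|$ is continuous for every $a\in A$.

After functional calculus we may thus assume that $\Pi_t(f)$ is a projection on an interval around $0$. There $\|\Pi_t(f\cdot gf)\|$ is continuous with values in $\{0,1\}$, so it vanishes for $g\neq e$. Hence $\Pi_t(f)$ is an abelian projection, and has rank at most one in irreducible representations. For small $|t|$, the projection $q_t$ is at distance less than $1$ from $\sum_i\Pi_t(c_ifc_i^*)$, which proves the bound.
\end{proof}

\subsection{Commutativity}

\begin{thm}\label{homoclinic}
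The following hold.
\begin{enumerate}
\item[(a)] For every $y\in Z+\Lambda$, the group $\pi_y(R)$ is abelian. If $y\notin Z$, then $y$ has a partner.
\item[(b)] There is $\ell\in\Hom(R,\R)$ such that $\exp(\ell)$ has a partner and $p\ell\to0$ pointwise as $p\to\infty$ in $P$.
\item[(c)] There is a nonzero $P$-equivariant homomorphism $R\to\Z P$.
\end{enumerate}
\end{thm}

\begin{proof}
We proceed through a series of claims.

\begin{claim}\label{small}
If $(y_t)$ is a segment with $y_0\in Z$, then $\sigma_t(R)$ is abelian for small $|t|$.
\end{claim}

\cpf{small} Fix $y\in(Z+\Lambda)\setminus Z$, and let $\pi=\pi_y$ and $m$ be as in Lemma \ref{blocks}. Choose $b\in C^*(R)_+$ and $f\in C(X)_+$ such that $\pi(b)$ is a projection of rank $m$ inside one isotypic component and $\pi(f)$ is the projection onto $\delta_e$. For any $k$, the representation $\pi\otimes\sigma_0^{\otimes k}$ is weakly contained in $\pi\otimes\lambda_P$, hence in $\pi$. So Lemma \ref{stability} applies to $\Pi_t=\pi\otimes\sigma_t^{\otimes k}$, with $q_0=\pi(b)\otimes1$. Fix $t$ so small that its conclusion holds and $\|q_t-q_0\|<1/10$.

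We show that the irreducible summands of $\sigma_t^{\otimes k}|_R$ have dimension at most $m$. Choose $h_j\in H$ such that the projections $e_j=\pi(v_{h_j}bv_{h_j}^*)$ are orthogonal. As $\pi(v_r)-1$ is compact, $\|(\pi(v_r)-1)e_j\|\to0$ for $r\in R$. On an ultrapower of the Hilbert space, let $\mathcal M$ be the von Neumann algebra generated by bounded sequences from $\Pi_t(A)$. Put
\[p=(e_j\otimes1)_j,\qquad q=(\Pi_t(v_{h_j})q_t\Pi_t(v_{h_j})^*)_j\in\mathcal M.\]
Then $\|p-q\|\leq1/10$. The projection $p$ commutes with $R$, and its range contains a copy of $\sigma_t^{\otimes k}|_R$. By the Amitsur--Levitzki theorem, $q\mathcal Mq$ satisfies the standard polynomial identity of degree $2m$.

Average $q$ over the amenable group $R$ and take a spectral projection. This gives a projection $q'\in\mathcal M$ that commutes with $R$ and satisfies $\|q'-p\|\leq1/5$. It is equivalent to $q$ in $\mathcal M$, and to $p$ in the commutant of $R$. So $\sigma_t^{\otimes k}(C^*(R))$ satisfies the same identity, which fails in matrix algebras of size larger than $m$.

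Use this for $k=1$ and for some $k$ with $2^k>m$. Suppose that $\sigma_t|_R$ has an irreducible summand $\rho$ with $2\leq\dim\rho\leq m$. By Lemma \ref{blocks} and \eqref{normcont}, its conjugates $h\rho$ tend pointwise to the trivial representation as $h\to\infty$ modulo $R$.

If $\rho_1,\rho_2$ are finite-dimensional irreducible representations with this property, then $\rho_1\otimes h\rho_2$ has it too, and is irreducible for $h$ far out. Indeed, choose finite sets $F_i\subset R$ on which $\rho_i$ is irreducible. On $F_1$ the tensor product approaches $\rho_1\otimes1$. On $hF_2h^{-1}$ it approaches $1\otimes\rho_2$. Irreducibility of a finite set of matrices is an open condition. By induction, $\sigma_t^{\otimes k}|_R$ has an irreducible summand of dimension $(\dim\rho)^k>m$, a contradiction.
\cend

By Proposition \ref{setup}(b), some segment starts in $Z$ and leaves it. Restarting at a last exit time and shortening, we obtain a segment $(y_t^*)$ such that $y_0^*\in Z$, while $y^*_t\notin Z$ and $\pi_{y_t^*}(R)$ is abelian for $0<t\leq1$.

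\begin{claim}\label{multone}
If $y\in(Z+\Lambda)\setminus Z$ and $\pi_y(R)$ is abelian, then $y$ has a partner.
\end{claim}

\cpf{multone} Now $\rho$ in Lemma \ref{blocks} is a character $\chi\neq0$, and $p\chi\to0$ as $p\to\infty$. So $\chi$ is proper, and it suffices to show that $m=1$. This is clear in type (II), where $P$ is torsion-free. In the other types $P$ has trivial amenable radical, so it is icc.

Apply Lemma \ref{stability} to $\Pi_t=\pi_y\otimes\pi_{y^*_t}$ as in Claim \ref{small}, with $\pi_y(b)$ the projection onto the $\chi$-eigenspace. Let $\chi_t$ be an eigenvalue of $R$ in $\pi_{y^*_t}$, with $t>0$ small. The groups $P_\chi$ and $P_{\chi_t}$ are finite. By B.~H.~Neumann's lemma, there is $p$ such that $P_\chi\cap P_{p\chi_t}$ is trivial. Put $\chi'=\chi+p\chi_t$.

By \eqref{normcont}, all translates of $\chi_t$ are close to $0$. So $b(p'\chi')$ is close to $1$ for $p'\in P_\chi$ and close to $0$ otherwise. The stabilizer of $\chi'$ therefore lies in $P_\chi$. It then fixes $p\chi_t$, so it is trivial. Thus $\varpi_{\chi'}$ is an irreducible summand of $\Pi_t$, in which $q_t$ has rank $|P_\chi|=m^2$. Hence $m^2\leq m$.
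\cend

We can now prove (b). Choose partners $\chi_t$ of $y_t^*$ continuously for $0<t\leq1$, and put $\chi_0=0$. By \eqref{normcont}, this is a continuous path. The eigenlines of the $p\chi_t$ are orthogonal and norm continuous for $t>0$, so \eqref{normcont} also gives
\begin{equation}\label{unif}
p\chi_t\to0\quad\text{as }p\to\infty,\text{ uniformly in }t.
\end{equation}
Lift the path to $\Hom(R,\R)$, starting at $0$, and let $\ell$ be the endpoint. This proves (b). Note that $\ell$ has trivial stabilizer.

\begin{claim}\label{propagate}
If $(y_t)$ is a segment, $y_0\notin Z$ and $\sigma_0(R)$ is abelian, then $\sigma_t(R)$ is abelian for small $|t|$.
\end{claim}

\cpf{propagate} Let $\chi$ be a partner of $y_0$, and let $Y_0=\{0\}\cup P\chi$, a countable compact invariant set. For all but countably many $s$, neither $\chi'=\exp(s\ell)$ nor any $\chi'-p\chi'$ with $p\neq e$ belongs to $Y_0-Y_0$. Then $C=\chi'+Y_0$ is disjoint from $Y_0$ and from its own nontrivial translates. Far translates of $C$ approach $Y_0$. So $C$ consists of free points and is open in the closed invariant set $Y_0\cup PC$.

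Take such an $s$ very small. Choose $r$ with $\chi(r)\neq1$. Since $\ell$ is bounded on the conjugacy class of $r$, none of the paths $\exp(us\ell)+p\chi$, $u\in[0,1]$, passes through $0$. Far translates of each path tend to $0$, so the paths are proper. By Lemma \ref{partners}(a), every $\chi'+p\chi$ has a partner. By Lemma \ref{family}(b), so does their limit $\chi'$. As $C$ is totally disconnected, partners can be chosen continuously on $C$.

Consider $\Pi_t=\varpi_{\chi'}\otimes\sigma_t=\Ind_R^H(\chi'\otimes\sigma_t|_R)$, so that $\Pi_0=\bigoplus_p\varpi_{\chi'+p\chi}$. Let $b\in C^*(R)_+$ represent $1_C$ on $Y_0\cup PC$, and take $f$ from Lemma \ref{partners}(c). Then $\Pi_0(b)$ and $\Pi_0(f)$ are rank one projections in $C(C,\K)$, and they are equivalent because $C$ is totally disconnected. Lemma \ref{stability} applies with $m=1$, so $q_t$ is an abelian projection for small $|t|$.

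On the $R$-invariant subspace that carries $\chi'\otimes\sigma_t|_R$, the element $b$ acts as $1$ when $t=0$. By \eqref{normcont}, $q_t$ is the identity on this subspace for small $|t|$. Hence $\sigma_t(R)$ is abelian.
\cend

Along a segment starting in $Z$, the set of $t\in\R$ for which $\sigma_t(R)$ is abelian contains $0$ and is closed. It is open by Claims \ref{small} and \ref{propagate}. With Claim \ref{multone}, this proves (a).

For (c), take $y\in(Z+\Lambda)\setminus(Z+\Lambda_1)$ and a partner $\chi$. Let $c_g$ be the loop at $y$ that turns the first circle coordinate at the site $g$ once around. These loops shrink to $y$ as $g\to\infty$. After discarding finitely many, their union is compact and disjoint from $Z+\Lambda_1$, while its far translates approach $Z+\Lambda_1$. So its inclusion in $X$ is proper. By Lemma \ref{partners}(b), for $g$ far out, $c_g$ has a closed loop of partners $\chi_t$ that stays as close as we like to $\chi$. As before, it satisfies \eqref{unif}. Therefore
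\[\psi(r)=\sum_{p\in P}\operatorname{wind}\big(t\mapsto(p\chi_t)(r)\big)\,p\]
is a finite sum of winding numbers, and it defines an equivariant homomorphism $R\to\Z P$.

Suppose that $\psi=0$. Then $\chi_t=\chi+\exp(\ell_t)$ for a loop $\ell_t$ at $0$ in $\Hom(R,\R)$, and $p\ell_t\to0$ uniformly in $t$. We chose $\chi_t$ close to $\chi\neq0$, so the homotopy $\chi+\exp(s\ell_t)$, $s\in[0,1]$, avoids $0$. Hence it is proper. By Lemma \ref{partners}(a) and (b), it lifts to a null-homotopy of $c_g$ in $X$. This is impossible.
\end{proof}

\begin{cor}\label{cartan}
The group $H$ has an abelian normal subgroup $R$ of infinite index such that, in the notation of Section \ref{two}:
\begin{enumerate}
\item[(a)] there is a nonzero equivariant homomorphism $R\to\Z P$;
\item[(b)] $P$ acts faithfully on $\Hom(R,\R)$;
\item[(c)] $\varpi_\chi$ has an $X$-free summand for some proper $\chi$ in the path component of $0\in Y$.
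\end{enumerate}
\end{cor}

\begin{proof}
In types (I) and (II), $Z+\Lambda$ is dense in $X$. So the subgroup $R$ above is abelian, and Theorem \ref{homoclinic} gives everything.

Let $G$ be of type (III). Hyperbolic groups satisfy the Baum--Connes conjecture with coefficients \cite{La12}, so $G$ satisfies the conjecture \cite{OO01}. As $G$ is torsion-free, $A$ has no nontrivial projections. Hence $H$ is torsion-free.

The canonical trace of $H$ has the form $\mu\circ E$, so $\mathcal M=\mathrm L(H)$ is a twisted crossed product of $L^\infty(X,\mu)$ by $\Gamma$. Let $\Delta\colon\mathcal M\to\mathcal M\bar\otimes\mathrm L(\Gamma)$ be the dual coaction. The group $\Gamma$ is weakly amenable and biexact. So by \cite[Theorem 1.4]{PV14}, an amenable subalgebra of $\mathcal M\bar\otimes\mathrm L(\Gamma)$ either intertwines into $\mathcal M\otimes1$ in Popa's sense, or has a normalizer that is amenable relative to $\mathcal M\otimes1$. For $\Delta(\mathrm L(R))$ the second option fails, since the normalizer generates an algebra containing $\Delta(\mathcal M)$ and $\Gamma$ is nonamenable. The first option means that $\mathrm L(R)\prec_{\mathcal M}L^\infty(X,\mu)$. Thus $\mathrm L(R)$ has a nonzero type I summand. By \cite{Ka69}, the subgroup $R'$ of elements with finite $R$-conjugacy class then has finite index in $R$ and finite commutator subgroup. As $H$ is torsion-free, $R'$ is abelian.

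We check (a)--(c) for $R'$. For (a), restrict $\psi$ to $R'$ and compose with the embedding $\Z[H/R]\to\Z[H/R']$ that sums over fibres. An element acting trivially on $\Hom(R',\R)$ fixes $\ell$, so it lies in $R$. It also centralizes the torsion-free group $R'$, so it lies in $R'$. This is (b). Finally, $\exp(\ell)$ has infinite orbit, so its restriction $\chi$ to $R'$ is nonzero. Far translates of $\chi$ tend to $0$, so $\chi$ is proper, and $\Ind_{R'}^H\chi\supset\Ind_R^H\exp(\ell)$. This is (c).
\end{proof}

\section{\texorpdfstring{C$^*$}{C*}-superrigidity results for groups in class \texorpdfstring{$\mathcal B$}{B}}\label{Sec:rigid}

From now on $R$ is the abelian subgroup from Corollary \ref{cartan}. Lemma \ref{GP} applies to both $X$ and $Y$. We denote their sets of proper points by $X_{\rm pr}$ and $Y_{\rm pr}$.

\subsection{Reconstruction of the quotient group}

\begin{thm}\label{match}
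The group $R$ is free abelian. There are an isomorphism $\delta\colon\Gamma\to P$ and a $\delta$-equivariant bijection $\phi\colon X_{\rm pr}\to Y_{\rm pr}$ such that $\phi(x)$ is a partner of $x$. If $\gamma$ is a proper map from a locally path-connected space to $X$, then $\phi\circ\gamma$ is proper. On proper loops, $\phi$ induces an isomorphism $\pi_1(X)\cong\pi_1(Y)$.
\end{thm}

\begin{proof}
We first show that all proper points have partners.

\begin{claim}\label{summand}
If $\chi\in Y_{\rm pr}$ and $\varpi_\chi$ has an $X$-free summand, then $\chi$ has a partner.
\end{claim}

\cpf{summand} By Corollary \ref{cartan}(b) and Baire's theorem, some $\ell\in\Hom(R,\R)$ has trivial stabilizer. Then $\chi+\exp(s\ell)$ has trivial stabilizer for all but countably many $s$. Apply Lemma \ref{GP} to a path from $\chi$ to such a point. For small $\eta$, the new initial point is joined to $\chi$ by a proper path, and the new endpoint is moved by every nontrivial element of $F$. It is moved by all elements outside $F$ as well. Now use Lemma \ref{partners}(a).
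\cend

\begin{claim}\label{all}
The space $Y$ is path-connected, and all points of $X_{\rm pr}$ and $Y_{\rm pr}$ have partners.
\end{claim}

\cpf{all} Let $Y_a$ be the path component of $0$. By Corollary \ref{cartan}(c), Claim \ref{summand}, Lemma \ref{GP} and Lemma \ref{partners}(a), every proper point of $Y_a$ has a partner.

Along a proper path in $X$, having a partner is an open condition, by Proposition \ref{paths} applied to $(H,R)$. It is a closed condition by Lemma \ref{family}(b) applied to $(H,R)$, together with Claim \ref{summand}. Any two points of $X_{\rm pr}$ are joined by a proper path. So all of them have partners, and these lie in $Y_a$. As $X_{\rm pr}$ is dense in $X$, the corresponding representations separate the points of $A$. Hence $Y_a$ is dense in $Y$.

Let $\chi\in Y$, and choose $\chi_i\in Y_a$ converging to it. By Lemma \ref{GP}, we can move these points within their path components so that the convergent sequence becomes a proper map. By Lemma \ref{family}(b) and Claim \ref{summand}, its limit has a partner, and so lies in $Y_a$. Thus $\chi\in Y_a$.
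\cend

A path-connected compact metrizable abelian group is a product of circles \cite[Theorem 8.46]{HM13}, so $R$ is free abelian. By Claim \ref{all}, partners give a bijection $X_{\rm pr}/\Gamma\cong Y_{\rm pr}/P$, and both actions are free. By Lemma \ref{partners}(b), a map into this set lifts locally to a proper map into $X$ exactly when it lifts locally to a proper map into $Y$. Let $\mathcal G$ be the fundamental group formed with such loops and homotopies. By Lemma \ref{GP}, proper loops up to proper homotopy compute $\pi_1(X)$ and $\pi_1(Y)$. Path lifting thus gives exact sequences
\[1\to\pi_1(X)\to\mathcal G\to\Gamma\to1,\qquad1\to\pi_1(Y)\to\mathcal G\to P\to1.\]
Conjugation induces the natural actions on $\pi_1(X)=\Hom(N,\Z)$ and $\pi_1(Y)=\Hom(R,\Z)$.

Suppose that an element of $\pi_1(Y)$ maps to $g\neq e$ in $\Gamma$. It centralizes $\pi_1(X)\cap\pi_1(Y)$, which has countable index in $\pi_1(X)$. So $(g-1)\pi_1(X)$ is countable. This is false, since $\pi_1(X)\supset\Z^\Gamma$. Hence $\pi_1(Y)\subset\pi_1(X)$. Now $\pi_1(X)$ centralizes $\pi_1(Y)$, on which $P$ acts faithfully, so the two subgroups are equal. This gives $\delta$. Fix one pair of partners and define $\phi$ by continuation along proper paths. The remaining assertions follow from Lemma \ref{partners}(b).
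\end{proof}

\subsection{Reconstruction of the extension}

For $x\in X_{\rm pr}$, let $\mathcal L_x\subset\ell^2\Gamma$ be the $\phi(x)$-eigenline of $\pi_x|_R$. These lines form a line bundle over every proper map with locally path-connected domain. Let $\Sigma$ be the set of pairs $(x,\eta)$ with $\eta\in\mathcal L_x$ a unit vector. We form $\pi_1(\Sigma)$ using maps that are proper in $x$ and norm continuous in $\eta$. Since $\pi_2(X)=0$, Lemma \ref{GP} gives a central extension
\begin{equation}\label{central}
1\to\Z\to\pi_1(\Sigma)\to\pi_1(X)\to1.
\end{equation}
Let $\omega$ be its commutator pairing, an alternating form on $\pi_1(X)\cong\Z^{\mathbb N}$. On a proper torus in $X$, it is the first Chern class of $\mathcal L$ up to a fixed sign.

By Specker's theorem, every homomorphism from $\Z^{\mathbb N}$ to a countable free abelian group depends on finitely many coordinates \cite[\S94]{Fu73}. Hence
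\[\Hom(\pi_1(X),\Z)=N,\qquad\Hom(\pi_1(Y),\Z)=R,\qquad\omega\in\textstyle\bigwedge^2N.\]

\begin{prop}\label{obstruction}
The class $\omega$ is $\Gamma$-invariant. If $\omega=0$, then $G\cong H$.
\end{prop}

\begin{proof}
For $\tilde g\in G$ with image $g\in\Gamma$, let $U_{\tilde g,x}$ be the unitary intertwiner from $\pi_x$ to $\pi_{gx}$ that sends $\pi_x(u_{\tilde g})\delta_e$ to $\delta_e$. It is strongly continuous in $x$, and $U_{\tilde g'\tilde g,x}=U_{\tilde g',gx}U_{\tilde g,x}$. The fibre product $Q=G\times_\Gamma H$, formed using $\delta$, therefore acts on $\Sigma$ by
\[(\tilde g,h)\cdot(x,\eta)=(gx,\,U_{\tilde g,x}\pi_x(v_h)\eta).\]
This action commutes with scalars and covers the action of $\Gamma$, so $\omega$ is invariant. An element $(n,r)\in N\times R$ multiplies $\eta$ by $\overline{x(n)}\,\phi(x)(r)$.

Assume that $\omega=0$, so that $\pi_1(\Sigma)$ is abelian. We show that \eqref{central} splits, by an argument going back to Higman \cite{Hi52}. Let $S\subset X\cong\T^{\mathbb N}$ be the union of the coordinate circles. Its inclusion is homotopic to a proper map, over which $\mathcal L$ is trivial because $\dim S=1$. So the surjection $\pi_1(S)\to\pi_1(X)$ lifts to a homomorphism $\kappa\colon\pi_1(S)\to\pi_1(\Sigma)$. Let $K$ be the kernel of the surjection. Then $\kappa(K)\subset\Z$, and it suffices to prove that $\kappa(K)=0$.

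Let $w\in K$. Collapsing the first $j$ circles gives $w_j\in K$, and $\kappa(w_j)=\kappa(w)$ because the target is abelian. The loops $w_j$ shrink to the base point. So for any $\eps_j\in\{0,1\}$, infinite concatenation produces $z_j\in K$ with $z_j=w_j^{\eps_j}z_{j+1}^2$. Then $\kappa(z_1)=\kappa(w)\sum_j\eps_j2^{j-1}$ in the $2$-adic integers. The left side is an ordinary integer for each of the uncountably many choices, so $\kappa(w)=0$.

The set of retractions $\pi_1(\Sigma)\to\Z$ is thus nonempty. It is a torsor under $\Hom(\pi_1(X),\Z)$, and $Q$ acts on it. An element $n\in N$ translates it by the winding number of $x\mapsto x(n)$, up to sign. An element $r\in R$ translates it by the winding number of $x\mapsto\phi(x)(r)$, up to sign. So both $N$ and $R$ act simply transitively. The stabilizer in $Q$ of a retraction therefore maps isomorphically onto both $Q/R=G$ and $Q/N=H$.
\end{proof}

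\noindent An invariant element of $\bigwedge^2N$ is supported on a $\Gamma$-submodule of finite rank, and $\Z\Gamma$ has no nonzero submodule of finite rank. Hence $\omega=0$ in types (I) and (II). In type (III), $\omega$ lies in $(\bigwedge^2\Z^4)^{\Sp}$, which is infinite cyclic and pairs nontrivially with the symplectic form $\vartheta$ of $\Z^4$.

\subsection{Vanishing of the Chern class}

Let $G$ be of type (III), so that $X=T\times\T^\Gamma\times\T^\Gamma$. Fix distinct points $z_1,\dots,z_6\in\T\setminus\{1\}$. For a finite symmetric set $F\ni e$, let $\Xi_F\subset\{1,z_1,\dots,z_6\}^\Gamma$ consist of the configurations with $F$-separated support. Let $\Xi=\bigcap_F\Xi_F$ be the set of those supported on at most one site. Let $f_j$ be a continuous function of $\xi_e$ that equals $1$ at $z_j$ and $0$ at the other six values.

\begin{lem}\label{tiling}
For every $F$ there are a closed invariant set $\Xi'\subset\Xi_F$ carrying an invariant probability measure, and integers $w_1,\dots,w_6$, such that $1=\sum_jw_jf_j$ in the coinvariants of $C(\Xi',\Z)$.
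\end{lem}

\begin{proof}
Put $k=|F|$. Choose a finite symmetric $F_1\ni e$ so large that every $gF_1$ contains at least $k^2$ points of any maximal $F$-separated set. Order $F$ with $e$ first, and order $F_1^2$ with $F_1$ first.

Let $D_0$ be a maximal $F$-separated set, and let $D_1$ be a maximal $F_1^2$-separated subset of $D_0$. Send each $g\in\Gamma$ to the first point $t$ of $gF\cap D_0$, and then to the first point of $tF_1^2\cap D_1$. The fibres partition $\Gamma$ into cells of bounded size. The cell of $t\in D_1$ contains $tF_1\cap D_0$. So if a cell has $n$ sites, $n_0$ of them in $D_0$, then $k^2\leq n_0\leq n\leq kn_0$.

Write $n=qk+q'$ with $0\leq q'<k$, so that $q'<q\leq n_0$. List the points of $D_0$ in the cell by their position relative to $t$. Give weight $k+1$ to the first $q'$ of them, weight $k$ to the next $q-q'$, and weight $0$ to the rest. The total weight of the cell is $n$.

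Label each point of $D_0$ by its weight and by whether it lies in $D_1$. Encode these six labels by $z_1,\dots,z_6$, let $w_j$ be the weight of the $j$-th label, and let $\Xi'$ be the set of all labelings that arise. It is closed and invariant, and the cells are determined locally by the labeling. Moving mass to the centers of the cells proves the identity. Choosing $D_0$ and $D_1$ greedily, in the order given by independent uniform random labels, gives an invariant measure.
\end{proof}

\begin{prop}\label{vanish}
In type (III), $\omega=0$.
\end{prop}

\begin{proof}
Let $\zeta_0\in\T^\Gamma$ have value $-1$ at $e$ and value $1$ elsewhere. For each $s$ in a finite generating set of $\Gamma$, join $\zeta_0$ to $s\zeta_0$ by a path of nontrivial configurations supported on $\{e,s\}$. Let $\Theta$ consist of all translates of these paths, together with the trivial configuration $0$. Then $\Theta$ is closed and invariant, and $\Theta\setminus\{0\}$ is dense and path-connected. Put $Z_F=T\times\Xi_F\times\Theta$ and $Z_\infty=T\times\Xi\times\Theta$.

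The set $C_j=\{x\in Z_\infty:f_j(x)=1\}$ is compact, open in $Z_\infty$, and disjoint from its nontrivial translates. The map $\phi$ is continuous on $C_j$, because $C_j$ lies in a properly embedded copy of $T\times\T^\Gamma$. Lemma \ref{partners}(c) gives $b_j\in C(Y)$ whose image in $A_{Z_\infty}$ is the projection onto $\mathcal L|_{C_j}$. In particular, $b_j\circ\phi=f_j$ at all proper points of $Z_\infty$. By \eqref{usc} and functional calculus, we may assume that $b_j$ is a projection in $A_{Z_F}$ for all large $F$.

\begin{claim}\label{position}
If $F$ is large, then $b_j(\phi(x))=f_j(x)$ for all $x=(x',\xi,\zeta)\in Z_F$ with $\zeta\neq0$.
\end{claim}

\cpf{position} Move $\zeta$ to $\zeta_0$ inside $\Theta\setminus\{0\}$. This is a proper path in $Z_F$. Along it $b_j\circ\phi$ is continuous with values in $\{0,1\}$, so it is constant. We may thus assume that $\zeta=\zeta_0$. The inclusion of $T\times\T^\Gamma\times\{\zeta_0\}$ is proper, so $b_j\circ\phi$ is uniformly continuous on this set. For large $F$, every $\xi\in\Xi_F$ agrees on a large finite set with some $\xi'\in\Xi$. Hence $b_j(\phi(x))=b_j(\phi(x',\xi',\zeta_0))=f_j(x)$.
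\cend

The restrictions of $\mathcal L$ to the tori $T\times\{z_j\delta_e\}\times\{0\}$ are all isomorphic, with Chern class $\pm\omega$. Let $p\in M_n(C(T))$ be a projection representing this bundle. In $A_{T\times\Xi\times0}$, both $b_j$ and $pf_j$ belong to (matrices over) the ideal $C(T,\K)$ generated by $f_j$, and they define isomorphic bundles. By continuity of $K_0$, we get $[b_j]=[pf_j]$ in $K_0(A_{T\times\Xi_F\times0})$ for large $F$. Fix such an $F$ for which Claim \ref{position} holds. Take $\Xi'$, its invariant measure $\nu$, and the $w_j$ from Lemma \ref{tiling}.

By Claim \ref{position}, in each $\pi_x$ with $x\in T\times\Xi'\times(\Theta\setminus\{0\})$, the family $(\delta(g)b_j)_{g,j}$ is unitarily equivalent to $(gf_j)_{g,j}$. These representations are jointly faithful on $A_{T\times\Xi'\times\Theta}$. So $gf_j\mapsto\delta(g)b_j$ defines a unital homomorphism from $C(\Xi')$ to this algebra, under which translations are implemented by unitaries. Therefore, in $K_0$ of the quotient $B=A_{T\times\Xi'\times0}$,
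\begin{equation}\label{unit}
[1]=\sum_jw_j[b_j]=\sum_jw_j[pf_j].
\end{equation}

We detect the Chern class by twisting, in the spirit of \cite{HS08}. The form $\vartheta$ is $\Gamma$-invariant. So $\Gamma$ acts on the continuous field $\mathcal A$, over $[-1,1]$, of the noncommutative tori associated with $t\vartheta$. Its fibre at $0$ is $C(T)$. Form the reduced crossed product of $\mathcal A\otimes C(\Xi')$ by $\Gamma$, twisted by the same $C(\Xi',\T)$-valued cocycle as $B$. By exactness, $B$ is the inductive limit of its restrictions to the intervals $[-\eps,\eps]$. Hence $p$ extends to a continuous family of projections $p_t$ over the noncommutative tori, and \eqref{unit} holds for small $t$ with $p_t$ in place of $p$.

Apply the trace defined by $\nu$ and the canonical trace $\tau_t$ of the noncommutative torus. We get
\[1=\tau_t(p_t)\sum_jw_j\nu(f_j)=\tau_t(p_t)\qquad\text{for all small }t.\]
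By Elliott's trace formula \cite{El84}, $\tau_t(p_t)$ is the pairing of the Chern character of $p$ with $\exp(\pm t\vartheta)$. Its linear term in $t$ is $\pm\langle\omega,\vartheta\rangle t$. Thus $\langle\omega,\vartheta\rangle=0$, and so $\omega=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{rigid} and \ref{main}]
We have shown that $\omega=0$ for all three types, so Proposition \ref{obstruction} gives $G\cong H$. This is Theorem \ref{rigid}. Together with Theorem \ref{existence} and Proposition \ref{notW}, it gives Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wreath}]
These wreath products are of type (I) or (II), so they are $C^*$-superrigid. Let $D$ be a countably infinite direct sum of copies of $\Z/2$. Since $\mathrm L(\Z^d)\cong\mathrm L(D)$ as tracial algebras, $\mathrm L(\Z^d\wr\Gamma)\cong\mathrm L(D\wr\Gamma)$. The group $D\wr\Gamma$ has torsion, so $\Z^d\wr\Gamma$ is not $W^*$-superrigid. Part (a) is the case $d=1$, $\Gamma=\Z$. For (b), embed a torsion-free exact group $\Gamma_0$ in $\Z\wr(\Gamma_0*\mathbb F_2)$.
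\end{proof}

\end{document}
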